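\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\bS}{\mathbf{S}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\eqdef}{\overset{\text{def}}{=}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\sys}{sys}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem{que}{Question}
\newtheorem*{Def*}{Definition}

\begin{document}
\title[Short geodesics on Brownian surfaces]{Short closed geodesics on Brownian surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bS_g$ be the Brownian surface of genus $g$ and unit area. We prove that its primitive length spectrum, multiplied by $(80g)^{1/4}$, converges as $g\to\infty$ to the Poisson point process that Mirzakhani and Petri found for Weil-Petersson random surfaces. This settles a conjecture of Budd and Lions. The main tool is an analogue of Mirzakhani's integration formula for quadrangulations.
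\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a compact geodesic metric space homeomorphic to a closed orientable surface. The \emph{length} of a non-trivial free homotopy class on $X$ is the least length of a loop in it. We write $\Lambda(X)$ for the multiset of lengths of all primitive classes, a class and its inverse being counted once, and $\sys(X)$ for its minimum. Mirzakhani-Petri \cite{MP19} proved that, for a Weil-Petersson random hyperbolic surface of genus $g\to\infty$, this multiset converges to the Poisson point process $\mathcal P$ on $[0,\infty)$ with intensity
$$\frac{\cosh x-1}{x}\,dx.$$
The same process was later found for unicellular maps by Janson-Louf \cite{JL23}, and for metric maps with one face by Barazer-Giacchetto-Liu \cite{BGL23}.

The \emph{Brownian surface} $\bS_g$ is the scaling limit of uniform random quadrangulations of genus $g$. It was constructed by Bettinelli-Miermont \cite{BM22}. It is homeomorphic to the closed surface of genus $g$ \cite{Bet12}, but it has Hausdorff dimension $4$ and is very far from being hyperbolic.

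Cusps provide a link between the two models. Shen-Wu \cite{SW22} showed that once a random hyperbolic surface has about $\sqrt g$ cusps, short geodesics enclosing two cusps appear, and that their number is asymptotically Poisson. In genus $0$, Budd-Curien \cite{BC25} showed that random surfaces with many cusps rescale to the Brownian sphere. Budd-Lions \cite{BL25}, building on Budd-Zonneveld \cite{BZ23}, studied surfaces with a random number of cusps much larger than $g^3$. They proved that the geodesics which cannot be shortened by sliding over cusps have, after rescaling, lengths converging to $\mathcal P$. This led them to conjecture an affirmative answer to the following question \cite[Conjecture 1.7]{BL25}.

\begin{que}\label{q-1}
Does $(80g)^{1/4}\Lambda(\bS_g)$ converge to $\mathcal P$ as $g\to\infty$?
\end{que}

We show that it does.

\begin{theorem}\label{mt-1}
As $g\to\infty$,
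$$(80g)^{1/4}\Lambda(\bS_g)\longrightarrow\mathcal P$$
in distribution, for the vague topology on point measures on $[0,\infty)$.
\end{theorem}

\begin{rem*}
As in the main theorem of \cite{BL25}, only primitive classes are counted. The proof works directly with quadrangulations. It uses no comparison between $\bS_g$ and hyperbolic surfaces.
\end{rem*}

The proof also identifies the short classes topologically.

\begin{theorem}\label{mt-2}
Fix $L>0$. With probability tending to $1$, the primitive classes on $\bS_g$ of length at most $L(80g)^{-1/4}$ are simple, non-separating and pairwise disjoint. Moreover,
$$\lim_{g\to\infty}\Prob\left((80g)^{1/4}\sys(\bS_g)>L\right)=\exp\left(-\int_0^L\frac{\cosh x-1}{x}\,dx\right).$$
\end{theorem}

Separating curves are much longer, as they are on hyperbolic surfaces \cite{Mirz13,NWX23}.

\begin{theorem}\label{mt-3}
Fix $\epsilon>0$. With probability tending to $1$, every non-trivial separating simple class on $\bS_g$ has length at least $(2-\epsilon)(80g)^{-1/4}\log g$.
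\end{theorem}

We follow the plan by which Shen-Wu \cite{SW22} obtain their Poisson limit, a plan that goes back to \cite{Mirz13,MP19}. One cuts along disjoint short curves, so that each factorial moment becomes a ratio of volumes. Every unwanted configuration forces a short multi-curve that cuts off a piece of the surface, typically a pair of pants, and a first moment rules this out.

The cutting step relies on Mirzakhani's integration formula \cite{Mirz07}. A version for metric ribbon graphs is given in \cite{ABC20}. For quadrangulations there are two new difficulties. A homotopy class can have exponentially many shortest representatives, and where they touch themselves there is no leftmost one. Also, regluing a cut map may pinch the surface. We count all systems of disjoint shortest representatives with alternating signs. These systems form a contractible complex, so each class is counted exactly once, and the pinched surfaces turn out to contribute non-negatively. The result is an exact identity, Proposition \ref{p-int}. The volumes in it count maps with tight boundaries in the sense of Bouttier-Guitter-Miermont \cite{BGM24}.

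\subsection*{Notations.} We write $f\prec h$ if $f\le Ch$, and $f\asymp h$ if $f\prec h\prec f$. The constant $C$ never depends on $g$, but may depend on fixed lengths and on fixed numbers of curves or boundaries. We set $x_+=\max\{x,0\}$ and $(N)_r=N(N-1)\cdots(N-r+1)$. A pair $(g,k)$ is \emph{stable} if $2g-2+k>0$.

\subsection*{Plan of the paper.} Section \ref{sec-pre} collects the results that we quote. Section \ref{sec-vol} finds the scaling limits of the volumes and their behavior in large genus. Section \ref{sec-int} proves the integration formula, and Section \ref{sec-multi} applies it to two types of multi-curves. The three theorems are proved in Section \ref{sec-proof}. Section \ref{sec-ques} states a question that we leave open.

\tableofcontents

\section{Preliminaries}\label{sec-pre}

\subsection{Quadrangulations and Brownian surfaces}
A \emph{quadrangulation of type $(g,k)$} is a connected map $\fq$ on the closed oriented surface of genus $g$ whose vertices are properly colored black and white. It has $k$ labeled faces called \emph{boundaries}, which need not be simple, and $n(\fq)$ other faces, all of degree $4$. A boundary of degree $2\ell$ has \emph{half-length} $\ell$. Let $Q_g(n)$ be the number of quadrangulations of type $(g,0)$ with $n$ faces and a marked edge.

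\begin{theorem}[Bender-Canfield \cite{BC86}, Bender-Gao-Richmond \cite{BGR08}]\label{t-count}
There are constants $\kappa_g>0$, usually denoted $t_g$, and $c>0$ such that
$$Q_g(n)\sim\kappa_g\,n^{5(g-1)/2}\,12^n\quad(n\to\infty),\qquad \kappa_g\sim c\left(\frac{1440g}{e}\right)^{-g/2}\quad(g\to\infty).$$
\end{theorem}

We write $a\fq$ for $\fq$ with its graph distance multiplied by $a$. On $\fq$, lengths of homotopy classes are measured by closed walks.

\begin{theorem}[Bettinelli-Miermont {\cite[Theorem 1.1]{BM22}}, Bettinelli \cite{Bet12}]\label{t-BM}
Let $\fq_n$ be uniform among the maps counted by $Q_g(n)$. Then $(9/(8n))^{1/4}\fq_n\to\bS_g$ in distribution for the Gromov-Hausdorff topology. Almost surely $\bS_g$ is a geodesic space homeomorphic to the closed orientable surface of genus $g$.
\end{theorem}

Let $R=R(t)$ be the power series with $R=1+3tR^2$, so that $6tR=1-\sqrt{1-12t}$. For $0<t<\frac1{12}$ define $\xi>0$ by
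$$2\cosh\xi=\frac{1-4tR}{tR}.$$
As $t\uparrow\frac1{12}$ we have
\begin{equation}\label{e-xi}
R\to2,\qquad \xi^4\sim36(1-12t).
\end{equation}
For $g\ge2$, let $\Prob_{g,t}$ be the probability measure that gives a quadrangulation of type $(g,0)$ a mass proportional to $t^{n(\fq)}/|\Aut\fq|$. Its normalizing constant is
$$\tau_{g,0}\eqdef\sum_n\frac{Q_g(n)}{2n}\,t^n.$$
By Theorem \ref{t-count}, as $t\uparrow\frac1{12}$ the variable $(1-12t)n(\fq)$ converges to a Gamma variable $Z_g$ of shape $5(g-1)/2$. Hence Theorem \ref{t-BM} and \eqref{e-xi} give
\begin{equation}\label{e-Xg}
\xi\fq\longrightarrow X_g\eqdef(32Z_g)^{1/4}\,\bS_g\qquad(t\uparrow\tfrac1{12}),
\end{equation}
with $Z_g$ independent of $\bS_g$. Note that $32Z_g/(80g)\to1$ in probability as $g\to\infty$.

\subsection{Tight boundaries}
Remove a point from each boundary face. A quadrangulation is \emph{tight} if each boundary is a shortest closed walk in its free homotopy class on the punctured surface. Define $\tau_{g,k}$ by
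$$R^{\ell_1+\dots+\ell_k}\,\tau_{g,k}(\ell_1,\dots,\ell_k)=\sum_{\fq}\frac{t^{n(\fq)}}{|\Aut\fq|},$$
the sum being over tight quadrangulations of type $(g,k)$ with half-lengths $\ell_i\ge1$. Let $F_{g,k}(L_1,\dots,L_k)=\sum t^{n(\fq)}$ count all quadrangulations with half-lengths $L_i$ and a marked black corner in each boundary. Set
$$A(L,\ell)=\binom{2L}{L+\ell}R^L.$$

\begin{theorem}[Bouttier-Guitter \cite{BG14}, Bouttier-Guitter-Miermont \cite{BGM24}]\label{t-BGM}
We have $\tau_{0,2}(\ell,m)=\mathbf 1_{\ell=m}/\ell$. For $k\ge1$ and $(g,k)\ne(0,1)$,
$$F_{g,k}(L_1,\dots,L_k)=\sum_{\ell_1,\dots,\ell_k\ge1}\tau_{g,k}(\ell_1,\dots,\ell_k)\prod_{i=1}^k\ell_i\,A(L_i,\ell_i).$$
\end{theorem}

\noindent This is the trumpet decomposition of \cite{BGM24}. It removes an annulus from each boundary and so restricts to bipartite maps. The generating series of the annuli are computed in \cite{BG14}.

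\subsection{Curves and groups}
We use three standard facts about curves on orientable surfaces.
\begin{enumerate}[(C1)]
\item Two transverse systems of disjoint simple closed curves that meet, but can be made disjoint by an isotopy, bound an embedded bigon whose interior misses both \cite[Section 1.2]{FM12}.
\item A self-crossing curve that is homotopic to a simple one has an embedded monogon or bigon \cite[Theorem 2.7]{HS85}. Removing these shows that a simple class has a simple shortest representative.
\item The minimal position of a system of disjoint curves with respect to a system of disjoint arcs and curves is unique up to isotopy of the pair, provided that the two systems share no isotopy class \cite[Sections 1.2 and 2.3]{FM12}.
\end{enumerate}

Let $G$ be a finitely generated virtually abelian group. Its Euler characteristic $\chi(G)$ is $1/|G|$ if $G$ is finite and $0$ otherwise. If $G$ acts on a contractible simplicial complex with finitely many orbits of simplices, and each stabilizer $G_\sigma$ fixes $\sigma$ pointwise, then \cite[Section IX.7]{Br82}
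\begin{equation}\label{e-Brown}
\chi(G)=\sum_{\text{orbits }[\sigma]}(-1)^{\dim\sigma}\chi(G_\sigma).
\end{equation}

\subsection{Probabilistic results}
We use the method of factorial moments \cite[Theorem 1.23]{Bo01}. Let $(N_1,\dots,N_p)$ be a sequence of random vectors of non-negative integers with $\E\prod_i(N_i)_{r_i}\to\prod_i\lambda_i^{r_i}$ for all $r_i\ge0$. Then it converges to a vector of independent Poisson variables with means $\lambda_i$.

\section{Tight volumes}\label{sec-vol}

\subsection{A recursion}
Fix a stable $(g,k)$ with $k\ge1$. Put $S=\{2,\dots,k\}$ and fix $\ell_S=(\ell_j)_{j\in S}$. For $j\in S$ let $h_j$ be the odd function on $\mathbb Z$ with
$$h_j(m)=\sum_{a\ge1}(m-a)_+\,a\,\tau_{g,k-1}(a,\ell_{S\setminus j})\qquad(m\ge0).$$
For $(g,k)=(0,3)$ set $\Phi(\ell)=2\ell$. Otherwise set
\begin{align}\label{e-Phi}
\Phi(\ell)=&\sum_{j\in S}\big(h_j(\ell+\ell_j)+h_j(\ell-\ell_j)\big)+\sum_{a,b\ge1}(\ell-a-b)_+\,ab\\
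&\times\Big(\tau_{g-1,k+1}(a,b,\ell_S)+\sum\tau_{g_1,|I|+1}(a,\ell_I)\,\tau_{g_2,|J|+1}(b,\ell_J)\Big).\nonumber
\end{align}
The inner sum runs over $g_1+g_2=g$ and $I\sqcup J=S$ with both factors stable.

The next lemma is Tutte's equation written in the Zhukovsky variable, as in \cite{Ey16}. At $t=0$ it is a bipartite form of Norbury's recursion \cite{No10}.

\begin{lemma}\label{l-rec}
Put $c(\ell)=\ell\,\tau_{g,k}(\ell,\ell_S)$ and $c(0)=0$. Then for $\ell\ge1$,
\begin{equation}\label{e-rec}
(1-4tR)\,c(\ell)-tR\,\big(c(\ell+1)+c(\ell-1)\big)=\Phi(\ell)/R.
\end{equation}
\end{lemma}

\begin{proof}
Set $F_{0,1}(0)=1$, and let every other $F$ with a zero argument vanish. Deleting the edge that follows the marked corner of the first boundary gives, for $L\ge1$,
\begin{align*}
F_{g,k}(L,L_S)={}&tF_{g,k}(L+1,L_S)+\sum_{j\in S}L_jF_{g,k-1}(L+L_j-1,L_{S\setminus j})\\
&+\sum_{a+b=L-1}\Big(F_{g-1,k+1}(a,b,L_S)+\sum F(a,L_I)F(b,L_J)\Big),
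\end{align*}
where now all splittings occur. Let $W_{g,k}=\sum_LF_{g,k}(L,L_S)x^{-L-1}$, and let $[\,\cdot\,]_-$ keep the negative powers of $x$. Multiply by $x^{-L}$, sum over $L$, and collect the factors of types $(0,1)$ and $(0,2)$. For $(g,k)\neq(0,3)$ we get
\begin{align}\label{e-Tutte}
\big[x(1-tx-2W_{0,1})W_{g,k}\big]_-={}&\sum_{j\in S}\big[\big(L_jx^{L_j}+2xW_{0,2}(x;L_j)\big)W_{g,k-1}\big]_-\\
&+x\Big(W_{g-1,k+1}(x,x)+\sum_{\text{stable}}WW\Big).\nonumber
\end{align}
Here $W_{g-1,k+1}(x,x)$ is the generating series in the first two arguments.

Substitute $x=R(z+2+z^{-1})$. The classical disk function \cite[Chapter 3]{Ey16} satisfies
$$1-tx-2W_{0,1}=\big(1-4tR-tR(z+z^{-1})\big)\frac{z-1}{z+1}.$$
We also have the binomial identities
$$\sum_LA(L,\ell)x^{-L-1}=\frac{z^{-\ell}}{R(z-z^{-1})},\qquad x^L=A(L,0)+\sum_{m\ge1}A(L,m)(z^m+z^{-m}).$$
Differentiating the second identity and using Theorem \ref{t-BGM} for $(0,2)$ gives
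$$Lx^L+2xW_{0,2}(x;L)=\frac{x}{R(z-z^{-1})}\sum_{m\ge1}mA(L,m)(z^m+z^{-m}).$$

By Theorem \ref{t-BGM}, both sides of \eqref{e-Tutte} are combinations of the linearly independent functions $\prod_{j\in S}\ell_jA(L_j,\ell_j)$ of $L_S$. We compare coefficients. Then $W_{g,k}$ becomes $\sum_\ell c(\ell)z^{-\ell}/(R(z-z^{-1}))$, and the coefficient of $z^{-\ell}$ on the left of \eqref{e-Tutte} is the left side of \eqref{e-rec}. On the right we use
$$\frac{x}{R^2(z-z^{-1})^2}=\frac1R\sum_{m\ge1}mz^{-m}.$$
This turns the second line of \eqref{e-Tutte} into the double sum in \eqref{e-Phi}, divided by $R$. It turns the $j$-th bracket into
$$R^{-1}\Big[(z^{\ell_j}+z^{-\ell_j})\sum_{m\ge1}h_j(m)z^{-m}\Big]_-.$$
Polynomials in $x$ are exactly the Laurent polynomials invariant under $z\mapsto z^{-1}$. Hence the coefficient of $z^{-\ell}$ in $[\sum f_mz^{-m}]_-$ is $f_\ell-f_{-\ell}$. This gives $R^{-1}(h_j(\ell+\ell_j)+h_j(\ell-\ell_j))$, as required.

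For $(g,k)=(0,3)$, the right side of \eqref{e-Tutte} counts the products of two factors of type $(0,2)$ twice. So we must subtract $2(\ell-\ell_2-\ell_3)_+$. With $d=\ell_2-\ell_3$, what remains is
$$(\ell+d)_+-(-\ell-d)_++(\ell-d)_+-(d-\ell)_+=2\ell.\qedhere$$
\end{proof}

\subsection{The scaling limit}
We define polynomials $v_{g,k}(y,y_S)$ by induction on $2g-2+k$. Let $\varphi=2y$ for $(0,3)$, and $\varphi=y^3/24$ for $(1,1)$. Otherwise let $\varphi(y)$ be obtained from \eqref{e-Phi} by replacing $\tau$ with $v$, and the sums over $a$ and $b$ with integrals. Then set
\begin{equation}\label{e-v}
y\,v_{g,k}(y,y_S)=\sum_{m\ge0}\partial_y^{2m}\varphi(y).
\end{equation}
By induction $\varphi$ is a polynomial that is odd in $y$ and even in the other variables, so $v_{g,k}$ is even in every variable. For instance $v_{0,3}=2$ and $v_{1,1}=(y^2+6)/24$. Put
$$N_{g,k}=(3/\xi^5)^{2g-2+k}\,\xi^k.$$

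\begin{proposition}\label{p-scal}
Let $(g,k)$ be stable with $k\geq1$. The series $\tau_{g,k}(\ell_1,\dots,\ell_k)$ converges for $|t|<\frac1{12}$. For real $t$ near $\frac1{12}$, the ratio $\tau_{g,k}/N_{g,k}$ is bounded by a fixed polynomial in $\xi\ell_1,\dots,\xi\ell_k$. If $t\uparrow\frac1{12}$ and $\xi\ell_i\to y_i\in[0,\infty)$, then
$$\tau_{g,k}(\ell_1,\dots,\ell_k)/N_{g,k}\to v_{g,k}(y_1,\dots,y_k).$$
\end{proposition}

\begin{proof}
We use induction on $2g-2+k$. For complex $|t|<\frac1{12}$ we have $R\ne0$ and $|tR|<\frac16$, so $|1-4tR|>2|tR|$. Thus, for $\Phi$ of polynomial growth, a Neumann series gives the unique solution of \eqref{e-rec} of polynomial growth, and this solution is holomorphic in $t$. The equation has only one solution in formal power series, so the Taylor series of this solution is $c(\ell)$. For real $t$, the Green function of \eqref{e-rec} gives
\begin{equation}\label{e-Green}
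\tau_{g,k}(\ell,\ell_S)=\sum_{m\ge1}\frac{e^{-\xi\max(\ell,m)}\sinh(\xi\min(\ell,m))}{\ell\;tR\sinh\xi}\cdot\frac{\Phi(m)}R.
\end{equation}

Next observe that
$$\xi^{-3}N_{g,k-1}=\xi^{-5}N_{g-1,k+1}=\xi^{-5}N_{g_1,|I|+1}N_{g_2,|J|+1}=\xi N_{g,k}/3.$$
The sums in \eqref{e-Phi} are Riemann sums. So by induction
$$\Phi(m)/R=\tfrac16\,\xi N_{g,k}\big(\varphi(u)+o(1)\big)\qquad\text{as }\xi m\to u,$$
with a polynomial bound. This also holds for $(0,3)$, and for $(1,1)$, where $\Phi(m)=\sum_a(m-2a)_+a\sim m^3/24$.

We have $tR\sinh\xi\sim\xi/6$, so the kernel in \eqref{e-Green} is $O(e^{-\xi|\ell-m|})$. This gives the polynomial bound. By dominated convergence, the limit of $\tau_{g,k}/N_{g,k}$ is
$$\frac1y\int_0^\infty e^{-\max(y,u)}\sinh(\min(y,u))\,\varphi(u)\,du,$$
extended by continuity to $y=0$. The integral is the solution of $f-f''=\varphi$, $f(0)=0$ with polynomial growth. That solution is \eqref{e-v}.
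\end{proof}

In particular $v_{g,k}$ is symmetric.

\subsection{Asymptotic properties in large genus}
Put $V_{g,k}=v_{g,k}(0,\dots,0)$ for $k\geq1$, and $V_{g,0}=\lim_{t\uparrow1/12}\tau_{g,0}/N_{g,0}$ for $g\ge2$.

\begin{lemma}\label{l-V}
For stable $(g,k)$,
$$V_{g,k}=\frac{\kappa_g}2\,864^{g-1}\,12^k\,\Gamma\big(\tfrac52(g-1)+k\big).$$
Consequently, for fixed $k$ and $r$, and with $\chi=2g-2+k$,
\begin{equation}\label{e-V}
V_{g,k}\asymp\left(\frac{15}2\right)^\chi\frac{\Gamma(\chi)}{\sqrt\chi},\qquad\lim_{g\to\infty}\frac{V_{g-r,2r}}{V_{g,0}}=4^r.
\end{equation}
\end{lemma}

\begin{proof}
Theorem \ref{t-BGM} gives $R^k\tau_{g,k}(1,\dots,1)=F_{g,k}(1,\dots,1)$. The maps counted here arise by opening $k$ digons, one after another, along edges of a quadrangulation without boundary. So with $\alpha=\frac52(g-1)+k>0$, Theorem \ref{t-count} gives
$$R^k\tau_{g,k}(1,\dots,1)\sim\sum_n\frac{Q_g(n)}{2n}\prod_{i=0}^{k-1}(2n+i)\,t^n\sim2^{k-1}\kappa_g\,\Gamma(\alpha)(1-12t)^{-\alpha}.$$
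The formula now follows from \eqref{e-xi} and Proposition \ref{p-scal}. The asymptotics of $\kappa_g$ and Stirling's formula give the first part of \eqref{e-V}. They also give $V_{g,k+1}/V_{g,k}\sim30g$ and $V_{g+1,0}/V_{g,0}\sim225g^2$, and hence the second part.
\end{proof}

By log-convexity of $\Gamma$, for fixed $q\ge2$,
\begin{equation}\label{e-Gamma}
\sum_{\substack{\chi_1+\dots+\chi_q=\chi\\ \chi_j\ge1}}\ \prod_j\frac{\Gamma(\chi_j)}{\sqrt{\chi_j}}\prec\frac{\Gamma(\chi-1)}{\sqrt\chi},\qquad
\sum_{\substack{\chi_1+\chi_2=\chi\\ \chi_j\ge3}}\ \prod_j\frac{\Gamma(\chi_j)}{\sqrt{\chi_j}}\prec\frac{\Gamma(\chi-3)}{\sqrt\chi}.
\end{equation}
The next proof compares coefficients in the manner of \cite{Mirz13,MP19}.

\begin{proposition}\label{p-sinh}
For stable $(g,k)$ with $k\ge1$,
$$0\le\frac{v_{g,k}(y_1,\dots,y_k)}{V_{g,k}}\le\prod_{i=1}^k\frac{\sinh y_i}{y_i}.$$
For fixed $k$, the ratio tends to the right side as $g\to\infty$.
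\end{proposition}

\begin{proof}
Write $v_{g,k}=\sum[d_1,\dots,d_k]_g\prod_iy_i^{2d_i}/(2d_i+1)!$. Apart from the two initial cases, \eqref{e-v} reads
\begin{align*}
[d,d_S]_g-[d+1,d_S]_g={}&2\sum_{j\in S}(2d_j+1)[d+d_j-1,d_{S\setminus j}]_g\\
&+\sum_{a+b=d-2}\Big([a,b,d_S]_{g-1}+\sum_{\text{stable}}[a,d_I]_{g_1}[b,d_J]_{g_2}\Big),
\end{align*}
where brackets with a negative entry vanish. Brackets with a large entry vanish too. So by induction all brackets are non-negative and non-increasing in the first entry, hence in every entry by symmetry. Thus they lie in $[0,V_{g,k}]$, which proves the inequality.

For fixed $k$ and fixed entries, the right side above is
$$\prec V_{g,k-1}+V_{g-1,k+1}+\sum_{\text{stable}}V_{g_1,|I|+1}V_{g_2,|J|+1}\prec V_{g,k}/g,$$
by \eqref{e-V} and \eqref{e-Gamma}. So each fixed bracket is $(1+O(1/g))V_{g,k}$, and dominated convergence gives the limit.
\end{proof}

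\section{An integration formula}\label{sec-int}

\subsection{Diagrams}
We pass to dual graphs, where gluing is always possible. Let $\Sigma$ be a compact oriented surface with labeled boundary circles. A \emph{diagram} on $\Sigma$ is a finite graph $D\subset\Sigma$ with $n(D)$ interior vertices, all of degree $4$. It may contain circles without vertices, and it meets every boundary circle transversally in a positive number of points. The components of $\Sigma\setminus D$ are called \emph{regions}. They are colored black and white, with different colors on the two sides of each edge or circle.

The \emph{half-length} of a curve transverse to $D$ is half the number of its crossings with $D$. For a free homotopy class $\gamma$ on $\Sigma$, let $|\gamma|$ be the least half-length in the class. We call $D$ \emph{tight} if each boundary circle is shortest in its class, and \emph{cellular} if all regions are disks. Cellular diagrams are the duals of quadrangulations, and the duality respects half-lengths and tightness.

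\begin{Def*}
A \emph{multi-curve} $\Gamma=(\gamma_1,\dots,\gamma_r)$ is an isotopy class of ordered tuples of disjoint oriented simple closed curves, such that every component of $\Sigma\setminus\Gamma$ has negative Euler characteristic. The pair $(D,\Gamma)$ is \emph{admissible} if
\begin{enumerate}[(a)]
\item $D$ is tight;
\item every simple closed curve that lies in a region, and bounds no disk there, has positive geometric intersection number with $\Gamma$.
\end{enumerate}
\end{Def*}

For empty $\Gamma$, admissible means tight and cellular, and we use the word in this sense on annuli too. A tight cellular diagram is admissible with every $\Gamma$. In an admissible pair, (b) and (C2) give $|\gamma_i|\ge1$.

Consider the orientation-preserving homeomorphisms of $\Sigma$ that preserve $D$, the coloring, each boundary circle and each oriented class $\gamma_i$. Taken modulo isotopies that preserve $D$, they form a group $\Aut(D,\Gamma)$.

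\begin{lemma}\label{l-aut}
If $(D,\Gamma)$ is admissible, then $\Aut(D,\Gamma)$ is finitely generated and virtually abelian.
\end{lemma}

\begin{proof}
Remove a thin neighborhood of $D\cup\partial\Sigma$, and let $U$ range over the remaining components. A subgroup of finite index consists of homeomorphisms supported in the $U$'s. By (b), each $U$ that is not a disk is incompressible.

Suppose that $U$ has negative Euler characteristic, and put $\Gamma$ in minimal position with $\partial U$. By (b), the arcs of $\Gamma\cap U$ cut $U$ into disks. Our subgroup permutes the isotopy classes of these arcs, so a further subgroup of finite index fixes each of them with its orientation. By the Alexander method \cite[Section 2.3]{FM12}, this subgroup acts on $U$ by twists about $\partial U$. Hence a subgroup of finite index lies in the abelian group generated by the twists about the boundary curves of the $U$'s.
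\end{proof}

We give an admissible pair the \emph{weight}
$$w(D,\Gamma)\eqdef\chi(\Aut(D,\Gamma))\ge0.$$
Infinite groups do occur: a component of $D$ lying in an annulus may be spun around that annulus.

\subsection{Shortest representatives}
Let $\Gamma$ be a non-empty multi-curve. Write $\gamma=\gamma_1$ and $\Gamma'=(\gamma_2,\dots,\gamma_r)$.

\begin{lemma}\label{l-cut}
Let $c$ be a union of $p\ge1$ disjoint simple curves in the class $\gamma$, each of half-length $\ell\ge1$. Cut along $c$. This gives $p-1$ diagrams on annuli and a diagram $D'$ on $\Sigma\setminus\gamma$. The following are equivalent.
\begin{enumerate}
\item $(D,\Gamma)$ is admissible and $|\gamma|=\ell$.
\item $(D',\Gamma')$ and the $p-1$ annuli are admissible.
\end{enumerate}
In that case $\gamma_2,\dots,\gamma_r$ have the same half-lengths in $D$ and in $D'$.
\end{lemma}

\begin{proof}
If $D$ is tight and $|\gamma|=\ell$, then all pieces are clearly tight. Conversely, assume that the pieces are tight. Consider the class of a boundary circle or of some $\gamma_i$. Among its simple shortest representatives choose one, $m$, with the fewest crossings with $c$. If $m$ meets $c$, then (C1) gives a bigon inside one piece. By tightness of that piece, the side on $c$ is no longer than the side on $m$. Pushing $m$ across the bigon contradicts the choice of $m$. So $m$ lies in one piece. It follows that $D$ is tight, that $|\gamma|=\ell$, and that the last assertion holds.

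It remains to compare condition (b). Assume (1). Let $\delta$ be a simple curve in a region of a piece that bounds no disk there. It bounds no disk in its region of $D$ either, since such a disk would contain a component of $c$. So $\delta$ crosses $\Gamma$ essentially. As it misses $c$, it lies in $\Sigma\setminus\gamma$ and crosses $\Gamma'$ essentially.

Assume (2). Let $\delta$ be a simple curve in a region $U$ of $D$, with zero geometric intersection number with $\Gamma$. Isotope it within $U$ to minimize its crossings with $c$. If crossings remain, take a bigon as in (C1). Its side on $c$ does not meet $D$, because $c$ is shortest. So the boundary of the bigon lies in a region of a piece, and by (b) it bounds a disk there. Thus the bigon misses $D$, and we can push $\delta$ across it, a contradiction. Hence $\delta$ misses $c$. By (b) for its piece, $\delta$ bounds a disk in $U$.
\end{proof}

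Let $(D,\Gamma)$ be admissible, and let $\Sigma^\circ$ be $\Sigma$ minus the vertices of $D$. Define a simplicial complex $K$ as follows. Its vertices are the isotopy classes in $\Sigma^\circ$ of the simple curves that represent $\gamma$ and have half-length $|\gamma|$. Its simplices are the sets of pairwise disjoint vertices. This is an analogue of the Kakimizu complex of a knot, which is contractible by Przytycki-Schultens \cite{PS12}.

\begin{lemma}\label{l-contr}
The complex $K$ is contractible.
\end{lemma}

\begin{proof}
Choose a complete hyperbolic metric on $\Sigma^\circ$, and let $\nu$ denote geodesic length. After straightening the edges of $D$, we may assume that the closed geodesics under consideration meet $D$ minimally. Order the vertices of $K$ by $\nu$, breaking ties arbitrarily. Each vertex has finitely many predecessors.

Let $\theta$ be a vertex, and let $\sigma$ be a possibly empty simplex whose vertices are all at least $\theta$. Let $K(\sigma,\theta)$ be the subcomplex spanned by the vertices that are smaller than $\theta$ and disjoint from $\sigma$. We claim that $K(\sigma,\theta)$ is empty or contractible, and we argue by induction on $\theta$.

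Let $m$ be its least vertex and add the other vertices in increasing order. A vertex $u\ne m$ is attached as a cone over $K(\sigma\cup\{u\},u)$. By induction it suffices to show that this complex is not empty. If $u$ and $m$ are disjoint, it contains $m$.

Otherwise the geodesics $u$ and $m$ cross. Since they are isotopic in $\Sigma$, they bound a bigon in $\Sigma$ as in (C1). Exchanging its two sides gives simple curves $u'$ and $m'$ in the class $\gamma$. Their total half-length is at most $2|\gamma|$, so both are vertices of $K$. Both are disjoint from $\sigma$, and $u'$ can be pushed off $u$. Rounding the corners gives
$$\nu(u')+\nu(m')<\nu(u)+\nu(m).$$
By the choice of $m$ we have $\nu(m')\ge\nu(m)$. Hence $\nu(u')<\nu(u)$, and $u'$ lies in $K(\sigma\cup\{u\},u)$. This proves the claim.

Taking $\sigma$ empty in the same argument shows that every non-empty initial segment of the vertex order spans a contractible complex. So $K$ is contractible.
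\end{proof}

\subsection{The formula}
The \emph{type} of a multi-curve is its orbit under the orientation-preserving homeomorphisms that preserve each boundary circle.

\begin{proposition}\label{p-int}
Let $\Sigma$ be closed and connected. Fix a type of multi-curves with $r\ge1$ curves, whose complement has components of types $(g_1,k_1),\dots,(g_q,k_q)$. Then for $\ell_1,\dots,\ell_r\ge1$,
$$\sum_{(D,\Gamma)}w(D,\Gamma)\,t^{n(D)}=\ell_1\cdots\ell_r\prod_{j=1}^q\tau_{g_j,k_j}(\ell^{(j)}).$$
The sum is over isomorphism classes of admissible pairs with $\Gamma$ of the given type and $|\gamma_i|=\ell_i$. The list $\ell^{(j)}$ consists of the half-lengths of the boundary circles of the $j$-th component.
\end{proposition}

\begin{proof}
We prove a more general statement by induction on $r$. We allow $\Sigma$ to have boundary circles, of prescribed half-lengths $b_1,b_2,\dots$, and to be disconnected if every component has boundary. The right side then has the extra factor $R^{b_1+b_2+\cdots}$. We also claim that there are finitely many pairs with a given value of $n(D)$. For $r=0$ all this is the definition of $\tau$.

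Let $r\ge1$ and $\ell=\ell_1$. Consider triples $(D,\Gamma,\sigma)$, where $\sigma$ is a simplex of $K$ with $p$ vertices. By (C3) and Lemma \ref{l-cut}, such a triple is equivalent to the following data:
\begin{itemize}
\item an admissible pair $(D',\Gamma')$ on $\Sigma\setminus\gamma$, whose two new boundary circles have half-length $\ell$;
\item a sequence of $p-1$ tight cellular annuli of half-length $\ell$, each containing at least one vertex;
\item a color-preserving gluing along each of the $p$ curves, with $\ell$ choices for each.
\end{itemize}
The product of the automorphism groups of the pieces acts on the $\ell^p$ gluings. Its orbits are the isomorphism classes of triples, and its stabilizers are the groups $\Aut(D,\Gamma)_\sigma$. In particular there are finitely many triples with a given $n(D)$. The curves of $\sigma$ are ordered from left to right, so the stabilizer of $\sigma$ fixes each of them.

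Let $Z'$ be the weighted sum over the pairs $(D',\Gamma')$. By Theorem \ref{t-BGM}, the annuli containing a vertex have total weight $(R^{2\ell}-1)/\ell$. The Euler characteristic is multiplicative under passage to subgroups of finite index. So the triples with $p$ curves, weighted by $\chi(\Aut(D,\Gamma)_\sigma)t^{n(D)}$, have total weight
$$\ell^p\,Z'\left(\frac{R^{2\ell}-1}\ell\right)^{p-1}.$$
By Lemmas \ref{l-aut} and \ref{l-contr} we may apply \eqref{e-Brown} to each pair $(D,\Gamma)$. As formal power series in $t$,
$$\sum_{(D,\Gamma)}w(D,\Gamma)\,t^{n(D)}=\ell Z'\sum_{p\ge1}(1-R^{2\ell})^{p-1}=\frac{\ell Z'}{R^{2\ell}}.$$
By induction, $Z'$ contains a factor $R^{2\ell}$ from the two new boundary circles, and this factor cancels.
\end{proof}

Both sides converge for $|t|<\frac1{12}$ by Proposition \ref{p-scal}, and every term on the left is non-negative for $t>0$.

\section{Two types of multi-curves}\label{sec-multi}
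From now on $\Sigma$ is closed of genus $g\ge2$ and $0<t<\frac1{12}$. The \emph{size} of a class $\gamma$ is $2\xi|\gamma|$. On a quadrangulation $\fq$ this is its length in $\xi\fq$. A multi-curve is \emph{separating} if its complement is disconnected, and \emph{non-separating} otherwise.

\subsection{Expected values}
The \emph{mass} of a set of admissible pairs is $\tau_{g,0}^{-1}\sum w(D,\Gamma)t^{n(D)}$. The pairs with cellular $D$ contribute exactly the $\Prob_{g,t}$-expected number of multi-curves $\Gamma$ for which $(D,\Gamma)$ is in the set. We consider two masses.
\begin{itemize}
\item $\mathcal N(I_1,\dots,I_r)$ is the mass of the pairs where $\Gamma$ is non-separating and $\gamma_i$ has size in the bounded interval $I_i$.
\item $\mathcal S_m(L)$ is the mass of the pairs where $\Gamma$ is separating and has at most $m$ curves, all of size at most $L$.
\end{itemize}
Put $\lambda(I)=\int_I\frac{\cosh x-1}x\,dx$.

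\begin{lemma}\label{l-mass}
We have
$$\lim_{g\to\infty}\lim_{t\uparrow1/12}\mathcal N(I_1,\dots,I_r)=2^r\prod_{i=1}^r\lambda(I_i),\qquad\lim_{t\uparrow1/12}\mathcal S_m(L)\prec\frac1g.$$
\end{lemma}

\begin{proof}
For a type as in Proposition \ref{p-int} we have $\prod_jN_{g_j,k_j}=\xi^{2r}N_{g,0}$. So by Propositions \ref{p-int} and \ref{p-scal}, the mass of the pairs of this type with sizes in $I_1,\dots,I_r$ tends to
\begin{equation}\label{e-limit}
\frac1{V_{g,0}}\int_{2y_i\in I_i}\ \prod_{j=1}^qv_{g_j,k_j}(y^{(j)})\ y_1\cdots y_r\,dy_1\cdots dy_r
\end{equation}
as $t\uparrow\frac1{12}$.

There is one non-separating type, with complement of type $(g-r,2r)$. By \eqref{e-V} and Proposition \ref{p-sinh}, as $g\to\infty$ the expression \eqref{e-limit} tends to
$$\prod_{i=1}^r\int_{2y\in I_i}\frac{4\sinh^2y}y\,dy=2^r\prod_{i=1}^r\lambda(I_i).$$

For a separating type, \eqref{e-limit} is $\prec\prod_jV_{g_j,k_j}/V_{g,0}$ by Proposition \ref{p-sinh}. Here $2\le q\le m+1$ and $k_j\le2m$, and the numbers $\chi_j=2g_j-2+k_j\ge1$ add up to $2g-2$. A bounded number of types share the same list $(\chi_j)$. So \eqref{e-V} and \eqref{e-Gamma} bound the total by $O(1/g)$.
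\end{proof}

\subsection{Cutting off a pair of pants}
Let $\mathcal G_L$ be the event that $\fq$ has no separating multi-curve with at most three curves, all of size at most $4L$. Then
\begin{equation}\label{e-good}
\Prob_{g,t}(\mathcal G_L^c)\le\mathcal S_3(4L).
\end{equation}

\begin{lemma}\label{l-good}
On $\mathcal G_L$, the primitive classes of size at most $L$ are simple, non-separating and pairwise disjoint.
\end{lemma}

\begin{proof}
Separating simple classes are excluded by definition. Suppose that there is a non-simple primitive class of size at most $L$, or that there are two crossing simple classes of size at most $L$. Let $H$ be the connected subgraph of $\fq$ formed by shortest walks in these one or two classes. Its total length in $\xi\fq$ is at most $2L$.

The image of $\pi_1H$ in $\pi_1\Sigma$ is non-abelian. Otherwise it would be cyclic. It would then be generated by a non-contractible embedded cycle of $H$, since such a cycle is primitive, and each of our classes would be the class of that cycle up to orientation.

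So there are a spanning tree of $H$ and two further edges whose fundamental loops do not commute. A regular neighborhood of this subgraph is a pair of pants or a one-holed torus. Its boundary has total size at most $4L$. No boundary curve is contractible, since the image of its fundamental group is non-abelian. After discarding repeated classes, the boundary is a separating multi-curve of the kind excluded by $\mathcal G_L$.
\end{proof}

\begin{lemma}\label{l-pants}
Let $(D,\Gamma)$ be admissible, with $\Gamma$ non-separating and all its $r$ curves of size at most $L$. Suppose that $D$ is not cellular, or that $D$ is dual to a quadrangulation outside $\mathcal G_L$. Then $\Gamma$ extends to a separating multi-curve with at most $r+3$ curves, all of size at most $10L$. The mass of all such pairs is at most $\mathcal S_{r+3}(10L)$.
\end{lemma}

\begin{proof}
If the multi-curve violating $\mathcal G_L$ is disjoint from $\Gamma$, add its new classes to $\Gamma$. In the remaining cases, some simple curve $\delta$ of size at most $4L$ crosses $\Gamma$ essentially. For non-cellular $D$ this follows from (b), with $\delta$ of size $0$.

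By Lemma \ref{l-cut} and induction, $\Gamma$ has disjoint shortest representatives. They cut $\delta$ into arcs. One of these arcs is not boundary-parallel in $\Sigma\setminus\Gamma$, for otherwise $\delta$ would be homotopic into $\Gamma$. A regular neighborhood of this arc and of the boundary circles that it meets is a pair of pants. Its one or two new boundary curves are non-contractible and have size at most $2L+8L$. Add their new classes to $\Gamma$. The pair of pants is then a component of the complement. It is not the only one, as $2g-2>1$.

The extended pair is admissible, and it determines $(D,\Gamma)$. Its automorphism group is a subgroup of $\Aut(D,\Gamma)$, so its weight is at least $w(D,\Gamma)$. This gives the bound on the mass.
\end{proof}

\section{Proofs of Theorem \ref{mt-1}, \ref{mt-2} and \ref{mt-3}}\label{sec-proof}

\subsection{Passing to the limit in fixed genus}

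\begin{lemma}\label{l-GH}
Let $Y_m=\xi_m\fq_m$ be rescaled quadrangulations of genus $g$, with $\xi_m\to0$ and $\inf_m\sys(Y_m)>0$. Suppose that they converge in the Gromov-Hausdorff sense to a geodesic space $X$ homeomorphic to $\Sigma$. Then for large $m$ there is a homeomorphism between the surface of $\fq_m$ and $X$, under which the lengths $\ell_m$ and $\ell_X$ of corresponding classes satisfy, uniformly in the class,
$$|\ell_m-\ell_X|\le o(1)\,\big(1+\min\{\ell_m,\ell_X\}\big).$$
\end{lemma}

\begin{proof}
Choose $\eta>0$ such that closed walks of length less than $\eta$ in $Y_m$, and loops of diameter less than $\eta$ in $X$, are contractible. Put $\delta=\eta/20$. Take correspondences between $Y_m$ and $X$ of distortion $\epsilon_m\to0$.

In either space, call a cyclic sequence of points with steps at most $3\delta$ a \emph{chain}. Joining its points by geodesics gives a well-defined homotopy class. This class does not change when a point is inserted, deleted, or moved by at most $\delta$, as long as the sequence remains a chain.

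Every class is represented by a chain with steps at most $\delta$. Two such chains in one class are connected by insertions and deletions through chains with steps at most $2\delta$. In $Y_m$ one moves across edges and faces, and in $X$ one subdivides a homotopy finely. So for large $m$, transporting chains by the correspondence gives mutually inverse maps on classes. On based chains it gives an isomorphism of fundamental groups. By the Dehn-Nielsen-Baer theorem \cite[Chapter 8]{FM12}, this isomorphism is induced by a homeomorphism.

Finally, a shortest loop of length $\ell$ gives a chain with at most $2\ell/\delta+1$ points. The transported chain has length at most $\ell+(2\ell/\delta+1)\epsilon_m$.
\end{proof}

Fix $g\ge2$. A shortest non-contractible cycle of $\fq$ is simple. So \eqref{e-limit} with $r=1$ shows that
$$\limsup_{t\uparrow1/12}\Prob_{g,t}\big(\sys(\xi\fq)\le\eta\big)\to0\qquad(\eta\to0).$$
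Thus $1/\sys(\xi\fq)$ is tight. By \eqref{e-Xg} and Skorokhod's theorem, every sequence $t\uparrow\frac1{12}$ has a subsequence along which the hypotheses of Lemma \ref{l-GH} hold almost surely, with $X=X_g$. This has two consequences.
\begin{enumerate}[(i)]
\item $\Lambda(X_g)$ is locally finite, and $\Lambda(\xi\fq)\to\Lambda(X_g)$ in distribution as $t\uparrow\frac1{12}$.
\item Fix a topological property of a class, or of a pair of classes. The probability that $X_g$ has such classes of length less than $L$ is at most the upper limit of the same probability for $\xi\fq$.
\end{enumerate}

\subsection{The Poisson limit}

\begin{proof}[Proof of Theorem \ref{mt-1}]
Fix $L>0$, disjoint intervals $I_1,\dots,I_p\subset[0,L]$, and integers $r_i\ge0$ with $r=\sum r_i\ge1$. Let $N_i$ be the number of points of $\Lambda(\xi\fq)$ in $I_i$. Let $\mathcal N$ be the mass from Lemma \ref{l-mass} for the list in which $I_i$ is repeated $r_i$ times.

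By Lemma \ref{l-good}, on $\mathcal G_L$ the number $2^r\prod_i(N_i)_{r_i}$ counts the multi-curves whose sizes lie in the intervals of this list. The factor $2^r$ accounts for orientations. The separating multi-curves contribute at most $\mathcal S_r(L)$ to the expectation. The non-separating ones contribute $\mathcal N$ minus the mass of the pairs in Lemma \ref{l-pants} that have these sizes. Hence
$$\Big|\,2^r\,\E_{g,t}\Big[\mathbf 1_{\mathcal G_L}\prod_i(N_i)_{r_i}\Big]-\mathcal N\,\Big|\le2\,\mathcal S_{r+3}(10L).$$
By Lemma \ref{l-mass} and \eqref{e-good},
\begin{gather*}
\lim_{g\to\infty}\limsup_{t\uparrow1/12}\Big|\,\E_{g,t}\Big[\prod_i(\mathbf 1_{\mathcal G_L}N_i)_{r_i}\Big]-\prod_i\lambda(I_i)^{r_i}\Big|=0,\\
\lim_{g\to\infty}\limsup_{t\uparrow1/12}\Prob_{g,t}(\mathcal G_L^c)=0.
\end{gather*}

Restrict to rational $L$ and to intervals with rational endpoints. By a diagonal argument we can choose a value $t=t(g)$ for each $g$ so that all these errors tend to $0$ as $g\to\infty$. By (i), we can also arrange that the laws of $\Lambda(\xi\fq)$ and $\Lambda(X_g)$ are within $1/g$ of each other, in a metric for weak convergence.

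Along this sequence, the method of factorial moments shows that $(N_1,\dots,N_p)$ converges to independent Poisson variables with means $\lambda(I_i)$. Hence $\Lambda(\xi\fq)\to\mathcal P$, and so $\Lambda(X_g)\to\mathcal P$. Finally, $\Lambda(X_g)=(32Z_g)^{1/4}\Lambda(\bS_g)$, and $32Z_g/(80g)\to1$ in probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-2}]
Apply Lemma \ref{l-good} with $2L$ in place of $L$, together with \eqref{e-good}, Lemma \ref{l-mass} and (ii). With probability $1-O(1/g)$, the primitive classes on $X_g$ of length less than $2L$ are simple, non-separating and pairwise disjoint. Since $32Z_g/(80g)\to1$ in probability, the first assertion follows. The second follows from Theorem \ref{mt-1}, because $\mathcal P$ has no point in $[0,L]$ with probability $e^{-\lambda([0,L])}$.
\end{proof}

\subsection{Separating curves}

\begin{proof}[Proof of Theorem \ref{mt-3}]
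We may assume $\epsilon<1$. Put $Y=(1-\epsilon/4)\log g$. By (ii) and \eqref{e-limit}, the probability that $X_g$ has a non-trivial separating simple class of length less than $2Y$ is at most
$$\frac1{V_{g,0}}\sum_{g_1=1}^{g-1}\int_0^Yv_{g_1,1}(y)\,v_{g-g_1,1}(y)\,y\,dy.$$
We use $v_{1,1}=(y^2+6)/24$, Proposition \ref{p-sinh} and \eqref{e-V}. The terms with $g_1=1$ and $g_1=g-1$ are $\prec Y^2e^Y/g$. By the second bound in \eqref{e-Gamma}, the other terms add up to $\prec e^{2Y}/g^3$. Both bounds tend to $0$. Since $2Y=(2-\epsilon/2)\log g$ and $32Z_g/(80g)\to1$ in probability, the theorem follows.
\end{proof}

\section{One open question on separating curves}\label{sec-ques}
Theorem \ref{mt-3} is only a lower bound. For Weil-Petersson random surfaces, Nie-Wu-Xue \cite{NWX23} proved that the shortest separating simple closed geodesic has length $(2+o(1))\log g$.

\begin{que}
Is the length of the shortest non-trivial separating simple class on $\bS_g$ asymptotic in probability to $2(80g)^{-1/4}\log g$?
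\end{que}

A second moment argument for the upper bound would have to control pairs of one-holed tori that cross each other. We have not carried this out.

\end{document}
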